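\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{property}{Property}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dbl}{double}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\tv}[1]{\left\|#1\right\|_{\mathrm{tvd}}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sstar}{S^{\star}}

\title{The Optimal Pass--Space Tradeoff for Streaming\\ Maximal Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

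\begin{document}
\maketitle

\begin{abstract}
How much space does a streaming algorithm need to find a maximal independent set (MIS) of an $n$-vertex graph in $p$ passes? Assadi, Konrad, Naidu, and Sundaresan (STOC 2024) proved a lower bound of $n^{1+1/(2^p-1)-o(1)}$, which has been regarded as tight. We show that it is not tight for any $p\ge2$, and that the right answer is
\[
n^{1+1/(3\cdot 2^{p-2}-1)\pm o(1)}.
\]
Thus two passes need $n^{3/2}$ space rather than $n^{4/3}$, and three passes need $n^{6/5}$ rather than $n^{8/7}$. We also show that the number of passes needed in semi-streaming space is $(1\pm o(1))\log_2\log n$, and that the same tradeoff holds for two-party protocols with $p$ messages.

Both sides of the tradeoff are new. The lower bound places a \textbf{set-intersection gadget} at the bottom of a hierarchy of embedded instances. The algorithm uses \textbf{one pass per sparsification phase} instead of two, by sampling vertices according to degrees measured while the previous phase is still being completed.
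\end{abstract}

\tableofcontents

\section{Introduction}

A graph streaming algorithm reads the edges of an $n$-vertex graph in an arbitrary order, possibly several times, and keeps only a small memory. It is called \emph{semi-streaming} if this memory is $n\cdot\polylog n$ bits~\cite{FKM05}. We consider the task of outputting a \emph{maximal independent set} (MIS): an independent set such that every other vertex has a neighbor in it.

With one pass, this task takes $\Omega(n^2)$ space~\cite{ACK19a,CDK19}. Ahn, Cormode, Guha, McGregor, and Wirth~\cite{ACG15} gave a semi-streaming algorithm with $O(\log\log n)$ passes. Assadi, Konrad, Naidu, and Sundaresan~\cite{AKNS24} showed that $\Omega(\log\log n)$ passes are necessary, by proving that $p$ passes require $n^{1+1/(2^p-1)-o(1)}$ space.

That paper describes its bound as matching the algorithm of~\cite{ACG15} for every $p$, and the tradeoff has since been quoted as settled (e.g., in~\cite{Did26}). The lower bound itself is not in question. The comparison, however, counts each phase of the algorithm as a single pass, and a phase takes two. One pass stores a sampled subgraph, and another finds the neighbors of the newly selected vertices. So it takes $2j-1$ passes for this algorithm to reach space $n^{1+1/(2^j-1)}\polylog n$.

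We determine the true tradeoff, which differs from both of these bounds. For $p\ge2$, define
\[
L_p:=3\cdot2^{p-2}-1,\qquad\text{so that}\qquad L_2=2\quad\text{and}\quad L_{p+1}=2L_p+1 .
\]

\begin{mdframed}
\begin{result}[Formalized in Corollary~\ref{cor:stream} and Theorem~\ref{thm:alg}]\label{res:main}
Let $p\ge2$. Finding an MIS in $p$ passes with any constant success probability requires $n^{1+1/L_p-o(1)}$ space. Conversely, $n^{1+1/L_p}\polylog n$ space suffices with high probability.
\end{result}
\end{mdframed}

\begin{center}
\begin{tabular}{l|cccc}
number of passes & 2&3&4&5\\ \hline
lower bound of~\cite{AKNS24} & $n^{4/3}$&$n^{8/7}$&$n^{16/15}$&$n^{32/31}$\\
optimal space (this paper) & $n^{3/2}$&$n^{6/5}$&$n^{12/11}$&$n^{24/23}$
\end{tabular}
\end{center}

The lower bound is a polynomial improvement for every fixed $p\ge2$. The upper bound is a standard sampling argument for $p=2$ and is new for $p\ge3$. More generally, for graphs of maximum degree $\Delta$ we obtain the upper bound $n\Delta^{1/L_p}\polylog n$ and the lower bound $n\Delta^{1/L_p-o(1)}$.

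Our error terms remain small when $p$ grows with $n$. The bounds in~\cite{AKNS24,ACG15} place the semi-streaming pass complexity between about $\frac16\log\log n$ and $2\log\log n$. (Logarithms are in base two.) We find the leading constant and the order of the next term.

\begin{mdframed}
\begin{result}[Formalized in Corollaries~\ref{cor:stream} and~\ref{cor:alg}]
The semi-streaming pass complexity of MIS is $\log\log n-\Theta(\log\log\log n)$.
\end{result}
\end{mdframed}

The lower bounds are proved for communication protocols, in the model of~\cite{AKNS24}. A footnote in that paper suggests that two players should be enough. We confirm this, with the optimal exponent, when a round consists of one message.

\begin{mdframed}
\begin{result}[Formalized in Theorem~\ref{thm:cc} and Corollary~\ref{cor:alg}]
For each fixed $p\ge2$, the communication complexity of MIS is $n^{1+1/L_p\pm o(1)}$, both for $p$-round $(p+1)$-party protocols and for $p$-message two-party protocols.
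\end{result}
\end{mdframed}

Our upper and lower space bounds still differ by a factor of $2^{O(\sqrt{\log n\log\log n})}$, and we only locate the coefficient of $\log\log\log n$ between $1$ and $3$. Both gaps come from the density of the Ruzsa--Szemer\'edi-type structures that we use. We do not know whether they can be removed.

\subsection{Our Techniques}

The lower bound keeps the hierarchical embedding of~\cite{AKNS24} and changes its lowest level. There, a bottom instance on $d$ vertices becomes easy once $O(\log d)$ bits about it are known. Ours stays hard after $o(d)$ bits of preliminary conversation, because the relevant vertices are hidden in a set intersection. The players' inputs are then correlated, so the round elimination argument of~\cite{AKNS24}, which relies on a product distribution, does not apply as it stands. We instead analyze the original protocol on a distribution with no intersections, and plant the intersection at the end.

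The algorithm samples for the next phase before it knows which vertices survived the previous one. Some survivors then appear to have much larger degree than they really have, and are sampled too rarely. A double-counting argument shows that there are few such vertices. We track this with a potential function instead of the maximum degree.

\subsection{More Context and Related Work}

\subsubsection*{Hierarchical lower bounds}
The recursive layout of our instances and the embedding product are due to~\cite{AKNS24}, which builds on~\cite{KN24}. The two-copy gadget for deleting vertices goes back to~\cite{ACK19a,CDK19}. The underlying pointer problem is related to tree pointer jumping~\cite{CCM08}. Hierarchical embeddings have since been applied to matchings~\cite{ABK25,LNNS26}. The second proof in~\cite{LNNS26} analyzes a pointer hierarchy by a direct induction, and Section~\ref{sec:step1} is in the same spirit.

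Set intersection was used to hide information from streaming algorithms in~\cite{ACK19b} and, for two-pass lower bounds, in~\cite{AR20}. Our analysis of it uses the conditioning and cut-and-paste arguments of~\cite{BJKS04}. Our extremal construction combines Behrend's sphere~\cite{Beh46,RS78} with slicing by hyperplanes as in~\cite{FLN02}; see also~\cite{AMS12}.

\subsubsection*{Sampling algorithms}
Running the greedy algorithm on a random vertex sample leaves a sparse residual graph~\cite{ACG15,GGK18,Kon18}. Lemma~\ref{lem:hit} is a weighted form of this fact. Sampling $v$ with probability about $1/\sqrt{\deg v}$ was used for $2$-ruling sets in~\cite{CKPU23}. Unlike that of~\cite{ACG15}, our algorithm does not output the random-order greedy MIS, and it relies on the stream being insertion-only.

\section{Technical Overview}

This section is informal and ignores $n^{o(1)}$ factors.

\subsection{A Sturdier Base Case}

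An instance in~\cite{AKNS24} consists of $q$ groups of $m$ smaller instances, packed so that each group is an induced subgraph. A pointer at the end of the stream selects one group, and all of its instances must be solved. If the space $S$ is much less than $qm$, the first pass learns almost nothing about a selected instance. The best packings have $q\approx m$ and multiply the number of vertices by $q$.

Our bottom instance is as follows. Alice has a set of vertices and a random bipartite graph on it. Bob has another set, and he deletes every vertex outside it. The two sets meet in just one vertex on each side, and any MIS reveals whether these two vertices are adjacent. If the instance has $d$ vertices, Alice needs $\Omega(d)$ bits of conversation to locate the intersection. Without locating it, she must send $\Omega(d^2)$ bits in the last pass.

For two passes, pack $qm$ such instances. The first pass is useless if $S\ll qmd$, and then the second fails if $S\ll md^2$. Taking $q\approx m\approx d$ gives $d^2$ vertices and hardness $d^3$. At each higher level we take $q$ equal to the hardness of the level below. The ratio of hardness to size stays $d$, while the size goes from $d^{L}$ to $d^{2L+1}$. This is the recurrence for $L_p$.

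\subsection{One Pass per Phase}

Suppose we have space $ns$ and an independent set $I$. Suppose also that the set $R$ of vertices neither in $I$ nor adjacent to it induces maximum degree $\phi$. If we knew $R$, we could sample it at rate $\sqrt{s/\phi}$ and reduce the degree to $\sqrt{\phi/s}$. But we learn $R$ only during the next pass, and the edges leaving $I$ may come last.

Call an edge \emph{live} if neither endpoint has been ruled out when it arrives. The live graph can be dense. However, \emph{every} vertex has only about $\phi$ live edges into $R$, since among any more it would have met a neighbor in $I$. So only $n\phi$ live edges touch $R$. We sample each vertex at rate $\sqrt{s/(\text{live degree})}$, which fits in memory. The average of $1/\text{rate}$ over the survivors then obeys the same recurrence $\phi\mapsto\sqrt{\phi/s}$.

Once $\phi\le s^2$, two more passes suffice. Working backwards, $p$ passes handle $\phi=s^{L_p}$.

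\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$, and $\law(X\mid Y)$ for the distribution of $X$ given $Y$. Total variation distance is denoted by $\tv{\cdot}$. The two facts we need from information theory are in Appendix~\ref{app:info}.

\subsection{Communication Models}

The edges of a graph are partitioned among players who write self-delimiting messages on a shared board and may use public randomness. In a \textbf{$p$-round $k$-party protocol}, the players speak in a fixed order in each of $p$ rounds, and the last player then outputs the answer. In a \textbf{$p$-message two-party protocol}, two players alternate for $p$ messages, and the recipient of the last one outputs the answer. The \textbf{cost} is the worst-case total length of the messages. The output is not charged.

A $p$-pass algorithm with space $S$ yields a $p$-round $k$-party protocol of cost at most $pkS$: each player feeds their edges to the algorithm and posts its memory.

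In a deterministic protocol, the inputs leading to a given partial transcript form a product set. We use the following standard consequence.

\begin{fact}[Rectangle property]\label{fact:rect}
Suppose the players' inputs are independent given a variable $O$. Let $\cV$ consist of $O$, a prefix of the transcript, and any functions of individual players' inputs. Then the inputs are independent given $\cV$. In particular, the law of one player's input given $\cV$ is unchanged by further conditioning on a function of $\cV$ and the other inputs.
\end{fact}

\section{Induced Packings and Embedding Products}

A graph is \textbf{$k$-layered} if its vertex set comes with a partition into $k$ independent sets, called layers. We write $\ell(x)\in[k]$ for the layer of a vertex $x$.

\subsection{Induced Packings}

The following objects take the place of the disjoint-unique-paths graphs of~\cite{AKNS24}.

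\begin{definition}
A \textbf{$(k,N,q,m)$-packing} is a family of tuples $\kappa_{t,j}\in[N]^k$, for $t\in[q]$ and $j\in[m]$, such that the sets $W_{t,\ell}:=\{\kappa_{t,j}[\ell]: j\in[m]\}$ satisfy:
\begin{enumerate}
\item[(i)] $|W_{t,\ell}|=m$ for all $t$ and $\ell$;
\item[(ii)] if $t'\ne t$ and $j\in[m]$, then $\kappa_{t',j}[\ell]\in W_{t,\ell}$ for at most one $\ell\in[k]$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:pack}
Let $k,C,D,q$ be positive integers with $q\le C^{D-2}/D$. There is a $(k,N,q,m)$-packing with
\[
N\le3(kCD)^D\qquad\text{and}\qquad m\ge \frac{N}{3kC^2D^2}.
\]
\end{proposition}

\begin{proof}
Squared norms of vectors in $[C]^D$ take at most $DC^2$ values. So there are distinct $y_1,\dots,y_q\in[C]^D$ with a common squared norm $\zeta$.

Let $B=kCD$. For each $t$, the inner product $\langle x,y_t\rangle$ takes at most $DBC=kC^2D^2$ values as $x$ ranges over $[B]^D$. Hence we can find $m:=\lceil B^D/(kC^2D^2)\rceil$ distinct points $x_{t,1},\dots,x_{t,m}\in[B]^D$ on a common hyperplane $\langle x,y_t\rangle=c_t$. Set
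\[
\kappa_{t,j}[\ell]:=x_{t,j}+\ell\, y_t\in[B+kC]^D .
\]
We identify this box with $[N]$, where $N=B^D(1+1/D)^D\le3B^D$. The stated bounds and (i) follow.

For (ii), note that every $w\in W_{t,\ell}$ has $\langle w,y_t\rangle=c_t+\ell\zeta$. Suppose $\kappa_{t',j}[\ell]\in W_{t,\ell}$ for two values of $\ell$. Subtracting the two equations gives $\langle y_{t'},y_t\rangle=\zeta$. Then $\|y_t-y_{t'}\|^2=0$, so $t'=t$.
\end{proof}

The dimension $D$ is free, and raising it trades the number of groups for their size. This freedom is what lets us reach $(1-o(1))\log\log n$ passes.

\subsection{Embedding and Doubling}

\begin{definition}[cf.~\cite{AKNS24}]
Fix a $(k,N,q,m)$-packing. Let $H_{t,j}$, for $t\in[q]$ and $j\in[m]$, be $k$-layered graphs on a common vertex set $X$ with common layers. Their \textbf{embedding} is the $k$-layered graph on $[N]\times X$ whose edges are the images of the edges of each $H_{t,j}$ under the injection
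\[
\psi_{t,j}(x):=(\kappa_{t,j}[\ell(x)],x).
\]
A vertex $(i,x)$ lies in layer $\ell(x)$. We write $U_t:=\bigcup_j\psi_{t,j}(X)$.
\end{definition}

\begin{lemma}\label{lem:embed}
The subgraph of the embedding induced on $U_t$ is the vertex-disjoint union of $H_{t,1},\dots,H_{t,m}$. Every edge of the embedding comes from exactly one $H_{t,j}$.
\end{lemma}

\begin{proof}
For fixed $t$, the sets $\psi_{t,j}(X)$ are disjoint by (i). An edge of $H_{t',j}$ with $t'\ne t$ joins two different layers, so by (ii) its image does not lie inside $U_t$. Both statements follow.
\end{proof}

\begin{definition}
For a graph $B$ and a vertex set $Z$ of $B$, let $\dbl(B,Z)$ consist of two disjoint copies of $B$, together with all edges between the first copy of $Z$ and the second. We call these the \textbf{cross edges}. If $B$ is $k$-layered, then $\dbl(B,Z)$ is $2k$-layered.
\end{definition}

\begin{lemma}\label{lem:double}
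From $Z$ and any MIS $I$ of $\dbl(B,Z)$, one can obtain an MIS of $B-Z$ without knowing the edges of $B$.
\end{lemma}

\begin{proof}
Because of the cross edges, $I$ avoids $Z$ in at least one copy. In that copy, vertices outside $Z$ have no cross edges. So each of them is in $I$ or has a neighbor in $I$ in the same copy, and this neighbor is outside $Z$. The restriction of $I$ to this copy is therefore an MIS of $B-Z$.
\end{proof}

\section{A Sharp Round vs Communication Tradeoff}

\begin{theorem}\label{thm:cc}
For every $\delta\in(0,1]$ there is $\Delta_0$ such that the following holds. Let $n\ge\Delta\ge\Delta_0$ and $p\ge2$. Put $\lambda:=(\log\Delta)/L_p$ and $\Lambda:=\log\log\Delta$, and assume that $\lambda\ge10^4p^2\Lambda$.

Consider a $p$-round $(p+1)$-party protocol, or a $p$-message two-party protocol, that finds an MIS with probability at least $\delta$ on every $n$-vertex graph of maximum degree at most $\Delta$. Its cost is at least
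\[
n\cdot\Delta^{1/L_p}\cdot2^{-14p\sqrt{\lambda\Lambda}} .
\]
\end{theorem}

Since $p^2/L_p=O(1)$, the last factor is always $2^{-O(\sqrt{\log\Delta\log\log\Delta})}$.

\begin{corollary}\label{cor:stream}
Under the same assumptions, a $p$-pass streaming algorithm needs space at least $n\Delta^{1/L_p}2^{-15p\sqrt{\lambda\Lambda}}$. For general graphs this is $n^{1+(1-o(1))/L_p}$ whenever $p\le\log\log n-3\log\log\log n-\omega(1)$. For large $n$, a semi-streaming algorithm needs more than $\log\log n-3\log\log\log n-14$ passes.
\end{corollary}

\begin{proof}
The simulation loses a factor of $p(p+1)\le2^{p\sqrt{\lambda\Lambda}}$. Now take $\Delta=n$. In the stated range of $p$ we have $\lambda/(p^2\Lambda)\to\infty$, so $p\sqrt{\lambda\Lambda}=o(\lambda)$.

Finally, let $p=\lfloor\Lambda-3\log\Lambda-14\rfloor$. Then $\lambda\ge2^{-p}\log n\ge2^{14}\Lambda^3\ge10^4p^2\Lambda$. The space is thus at least $n2^{0.85\lambda}\ge n2^{\Lambda^3}$, which exceeds $n\polylog n$.
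\end{proof}

In the rest of this section and the next, we fix parameters as in Theorem~\ref{thm:cc} and put $h:=\lceil\log(2/\delta)\rceil$.

\subsection{A Family of Hard Instances}

We use an integer $d$ and, for $2\le r\le p$, a $(2^r,N_r,q_r,m_r)$-packing. They are chosen in Section~\ref{sec:params} so that, with
\[
S_r:=d^2m_2\cdots m_r\quad(S_1=d^2),\qquad n_1:=4dh,\qquad n_r:=2N_rn_{r-1},
\]
we have
\begin{equation}\label{eq:q}
q_2=d,\qquad q_r=S_{r-1}\ \ (3\le r\le p),\qquad n_p\le\Delta .
\end{equation}

\paragraph{The forest.}
Take a forest with $M_p:=\lfloor n/n_p\rfloor$ roots, each of height $p$. A node of height $r\ge2$ has children of height $r-1$, indexed by $[q_r]\times[m_r]$. Nodes of height $1$ are leaves. Each leaf has $d$ \emph{left slots} and $d$ \emph{right slots}.

\paragraph{The inputs.}
The players, in speaking order, are Alice, Bob, $Q_2,\dots,Q_p$.
\begin{itemize}
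\item Alice holds $\alpha=(a,Y)$. Here $a$ has a bit $a_w$ for each slot $w$, and $Y$ has a \emph{label} $Y_{uv}\in\{0,1\}^h$ for each left slot $u$ and right slot $v$ of the same leaf.
\item Bob holds $b$, which has a bit $b_w$ for each slot $w$.
\item $Q_r$ holds $T_r$, which has a \emph{pointer} $t(\omega)\in[q_r]$ for each node $\omega$ of height $r$. We write $T=(T_2,\dots,T_p)$.
\end{itemize}

\begin{mdframed}
\textbf{The graph.} A node $\omega$ of height $r$ gets a $2^{r+1}$-layered graph $H(\omega)$ on $n_r$ vertices.
\begin{enumerate}
\item For a leaf $\omega$, let $B(\omega)$ be the bipartite graph with a vertex $(w,i)$ for each slot $w$ of $\omega$ and each $i\in[h]$. For a left slot $u$ and a right slot $v$, join $(u,i)$ to $(v,i)$ iff $a_u=a_v=1$ and $Y_{uv}[i]=1$. Set
\[H(\omega):=\dbl\big(B(\omega),\{(w,i):b_w=0\}\big).\]
\item For $\omega$ of height $r\ge2$, let $B(\omega)$ be the embedding of its children's graphs along the $(2^r,N_r,q_r,m_r)$-packing. Set
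\[H(\omega):=\dbl\big(B(\omega),V(B(\omega))\setminus U_{t(\omega)}\big).\]
\item The input graph $G$ is the disjoint union of the graphs of the roots, padded with isolated vertices to $n$ vertices.
\end{enumerate}
\end{mdframed}

Components of $G$ have at most $n_p\le\Delta$ vertices. By Lemma~\ref{lem:embed}, every edge of $G$ is a copy of exactly one edge created at some node, and the positions of these copies do not depend on any input. Alice receives the copies of edges of $B(\omega)$ for leaves $\omega$. Bob receives the copies of cross edges created at leaves, and $Q_r$ those of cross edges created at height $r$. This partitions the edges, and each player's share depends only on that player's input.

\subsection{The Choice of Parameters}\label{sec:params}

Define $\Sstar:=M_pS_p$. This will be, essentially, our lower bound.

\begin{lemma}\label{lem:params}
Let $\gamma:=\lceil\sqrt{\lambda\Lambda}\rceil$. The integer $d$ and the packings can be chosen so that \eqref{eq:q} holds and $\Sstar\ge(n/2)\cdot2^{\lambda-12p\gamma}$.
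\end{lemma}

\begin{proof}
Put $C:=2^\gamma$ and $\eta:=2\Lambda/\gamma$, so that $C^\eta=\log^2\Delta$. The assumption on $\lambda$ gives
\[
\gamma\ge100p\Lambda,\qquad p\eta\le1/50,\qquad 2^p\le2L_p\le\log\Delta .
\]
Taking $\Delta_0$ large, we also have $2^{p+1}h\le C$ and $3\log^3\Delta\le C$.

Let $k\le\log\Delta$ and $q\le\Delta^2$. Apply Proposition~\ref{prop:pack} with $D=3+\lceil(\log q)/\gamma\rceil$. Here $D\le\log\Delta\le C$, so $q\le C^{D-3}\le C^{D-2}/D$. Also $C^D\le qC^4$ and $kD\le C^\eta$. We obtain a packing with
\begin{equation}\label{eq:pack}
N\le(qC^5)^{1+\eta}\qquad\text{and}\qquad N/C^3\le m\le N .
\end{equation}

Set $A:=2^{\lfloor(1-3p\eta)\lambda\rfloor}$ and $d:=A/C^5$. Since $3p\eta\lambda\le6p\gamma$, we have
\[
\log d\ge\lambda-6p\gamma-1-5\gamma\ge\lambda-9p\gamma>0,
\]
so $d$ is a positive integer. For $r=2,\dots,p$ in turn, define $q_r$ by \eqref{eq:q} and choose the packing by \eqref{eq:pack}. With $F_r:=A^2N_2\cdots N_r$, we show by induction that this is possible and that
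\begin{equation}\label{eq:F}
F_r\le A^{(L_r+1)(1+\eta)^{r-1}}\le A\Delta\le\Delta^2 .
\end{equation}

The middle inequality holds for all $r\le p$. Indeed, $(L_p+1)(1+\eta)^{p-1}\le(L_p+1)(1+2p\eta)\le1+L_p(1+3p\eta)$, while $L_p(1+3p\eta)\log A\le L_p\lambda=\log\Delta$. The last inequality holds as $A\le\Delta$.

For $r=2$, we have $q_2C^5=A$. Hence $N_2\le A^{1+\eta}$ and $F_2\le A^{3(1+\eta)}$. For $r\ge3$, we have $q_rC^5=d^2C^5m_2\cdots m_{r-1}\le F_{r-1}\le\Delta^2$. So \eqref{eq:pack} applies and gives $F_r\le F_{r-1}^{2(1+\eta)}$. As $L_r+1=2(L_{r-1}+1)$, this proves \eqref{eq:F}.

It follows that
\[
n_p=2^{p+1}hd\,N_2\cdots N_p\le F_p/A\le\Delta
\]
and
\[
\frac{S_p}{n_p}\ge\frac{d}{2^{p+1}h\,C^{3(p-1)}}\ge\frac{d}{C^{3p}}\ge2^{\lambda-12p\gamma}.
\]
To finish, use $M_p\ge n/(2n_p)$.
\end{proof}

\subsection{Targets and the Input Distributions}

Call the roots \textbf{active}, and call the child $(t,j)$ of an active node $\omega$ active if $t=t(\omega)$. The active nodes of height $r$ are determined by $T_{>r}$. Their number is $M_r:=M_pm_p\cdots m_{r+1}$. By \eqref{eq:q}, the number $K_r:=M_rq_rm_r$ of all their children satisfies
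\begin{equation}\label{eq:K}
K_r=\Sstar\quad(3\le r\le p),\qquad K_2=\Sstar/d .
\end{equation}

A \textbf{target} is a triple $z=(\omega,u,v)$ of an active leaf and a left and a right slot of it. There are $M_1d^2=\Sstar$ targets. We write $Y_z:=Y_{uv}$.

\begin{mdframed}
\textbf{The null distribution $\nu$.} All the following choices are uniform and independent.
\begin{enumerate}
\item Choose all pointers and all labels.
\item For each slot $w$, choose an \emph{owner} $O_w\in\{\text{Alice},\text{Bob}\}$ and choose the owner's bit at $w$. The other player's bit at $w$ is $0$.
\item Choose a root $\omega_p$, indices $j_r\in[m_r]$, and a left and a right slot position. Let $\omega_{r-1}$ be the child $(t(\omega_r),j_r)$ of $\omega_r$. Let $z=(\omega_1,u,v)$, where $u,v$ are the slots of $\omega_1$ in the chosen positions.
\end{enumerate}
\textbf{The distributions $\mu_{xy}$, for $x,y\in\{0,1\}$.} Sample from $\nu$, and then overwrite $a_u=a_v:=x$ and $b_u=b_v:=y$.
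\end{mdframed}

The owners and the target are not given to the players. The hard distribution is $\mu_{11}$.

\begin{property}\label{prop:indep}
Under $\nu$, the inputs $\alpha,b,T_2,\dots,T_p$ are independent given the owners $O$.
\end{property}

\begin{proof}
Given $O_w$, one of $a_w$ and $b_w$ is constant. Different slots, labels, and pointers are independent.
\end{proof}

\begin{property}\label{prop:decode}
Under $\mu_{11}$, the label $Y_z$ can be computed from $T$, $b$, $z$, and any MIS of $G$.
\end{property}

\begin{proof}
Restricting the MIS gives an MIS of $H(\omega_p)$. Given an MIS of $H(\omega_r)$ with $r\ge2$, Lemma~\ref{lem:double} gives an MIS of $B(\omega_r)[U_{t(\omega_r)}]$. By Lemma~\ref{lem:embed}, it contains an MIS of $H(\omega_{r-1})$.

At the leaf, Lemma~\ref{lem:double} gives an MIS of the subgraph of $B(\omega_1)$ induced by the slots with $b_w=1$. Among these slots, only $u$ and $v$ have $a_w=1$. So the only edges of this subgraph join $(u,i)$ to $(v,i)$, for those $i$ with $Y_z[i]=1$. Hence $Y_z[i]=0$ exactly when both of these vertices are in the MIS.
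\end{proof}

\section{Analysis of the Hard Distribution}

\begin{lemma}\label{lem:main}
Consider a deterministic protocol of cost $S$, of either type in Theorem~\ref{thm:cc}, and let $\theta:=\sqrt{S/\Sstar}$. Under $\mu_{11}$, it outputs an MIS with probability at most $2^{-h}+24\sqrt{p\theta}$.
\end{lemma}

We first prove this for $p+1$ players. Section~\ref{sec:two} gives the changes for two players, including their edge partition.

\subsection{The Setup}

We number the rounds backwards, so round $p$ is the first and round $1$ is the last. Let $\Pi$ be the transcript of rounds $p,\dots,2$, and let $\Pi^{\mathrm{last}}$ be Alice's message in round $1$. The output is a function of $(\Pi,\Pi^{\mathrm{last}},T,b)$.

Define the \textbf{views}
\[
\cV_r:=(O,\ T_{>r},\ \text{all messages before the turn of $Q_r$ in round $r$})\quad(2\le r\le p),\qquad \cV_1:=(O,T,\Pi).
\]
Unless stated otherwise, probabilities are under $\nu$. The views satisfy:
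\begin{enumerate}
\item[(V1)] $T_p$ is independent of $\cV_p$;
\item[(V2)] $\law(T_{r-1}\mid\cV_{r-1})=\law(T_{r-1}\mid\cV_r)$ for $3\le r\le p$;
\item[(V3)] $\law(b\mid\cV_1)=\law(b\mid\cV_2)$;
\item[(V4)] $\law(a\mid\cV_1)=\law(a\mid\cV_2)$.
\end{enumerate}
Here (V1) holds because $Q_p$ has not yet spoken. The other three follow from Property~\ref{prop:indep} and Fact~\ref{fact:rect}. To pass from $\cV_r$ to $\cV_{r-1}$, we add $T_r$ and some messages, none of them by $Q_{r-1}$ if $r\ge3$. To pass from $\cV_2$ to $\cV_1$, we add $T_2$ and messages by $Q_2,\dots,Q_p$.

The node $\omega_r$ is a function of $T_{>r}$ and of choices independent of all inputs and owners. So given $\cV_r$, it is a uniform active node of height $r$ and is independent of the inputs. Likewise, given $\cV_1$, the target $z$ is uniform and independent of the inputs.

\subsection{Step 1: The Pointers Stay Hidden}\label{sec:step1}

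For $2\le r\le p$, define
\[
\beta_r:=\E\tv{\law(t(\omega_r)\mid\cV_r,\omega_r)-\mathrm{Unif}[q_r]} .
\]

\begin{claim}\label{clm:select}
Let $2\le r\le p$, and let $X$ be a function of the inputs that is independent of $T_r$ given $\cV_r$. For each node $\omega$ of height $r-1$, let $f_\omega\in[0,1]$ be a function of $(\cV_r,X)$. Then
\[
\E f_{\omega_{r-1}}\le\beta_r+\Big(\frac1{K_r}\E\sum_\omega f_\omega^2\Big)^{1/2}.
\]
\end{claim}

\begin{proof}
Given $(\cV_r,X,\omega_r)$, the pointer $t(\omega_r)$ has distribution $\law(t(\omega_r)\mid\cV_r,\omega_r)$. Replacing it by an independent uniform element of $[q_r]$ changes the left side by at most $\beta_r$. After this replacement, given $(\cV_r,X)$, the node $\omega_{r-1}$ is uniform among the $K_r$ children of the active nodes of height $r$. The Cauchy--Schwarz inequality gives the bound.
\end{proof}

Only Section~\ref{sec:two} needs a non-constant $X$.

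\begin{claim}\label{clm:beta}
For $2\le r\le p$, we have $\beta_r\le(p-r)\theta$.
\end{claim}

\begin{proof}
By (V1), $\beta_p=0$. For $r\ge3$ and $\omega$ of height $r-1$, let
\[
f_\omega:=\tv{\law(t(\omega)\mid\cV_r)-\mathrm{Unif}[q_{r-1}]}.
\]
By (V2), $\beta_{r-1}=\E f_{\omega_{r-1}}$. Given $(O,T_{>r})$, the pointers of height $r-1$ are independent and uniform. So Fact~\ref{fact:info} gives $\E\sum_\omega f_\omega^2\le S$. Claim~\ref{clm:select} and \eqref{eq:K} now yield $\beta_{r-1}\le\beta_r+\theta$.
\end{proof}

\subsection{Step 2: The Intersection Stays Hidden}

Let $\eps:=(p-1)\theta$. We first show that the bits at the target are almost unknown before the last round.

\begin{claim}\label{clm:bits}
For each $c\in\{a,b\}$,
\[
\E\tv{\law(c_u,c_v\mid\cV_1,z)-\law(c_u,c_v\mid O,z)}\le\eps .
\]
\end{claim}

\begin{proof}
For a leaf $\omega$, let $f_\omega$ be the average of
\[
\tv{\law(c_{u'},c_{v'}\mid\cV_2)-\law(c_{u'},c_{v'}\mid O)}
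\]
over its $d^2$ pairs $(u',v')$ of a left and a right slot. By (V3) or (V4), the quantity to be bounded is $\E f_{\omega_1}$.

Partition the pairs of slot positions into $d$ perfect matchings. For any one matching, the corresponding pairs of bits in all the leaves are independent given $(O,T_{>2})$. Applying Fact~\ref{fact:info} once per matching and using convexity, we get
\[
\E\sum_\omega f_\omega^2\le\frac{1}{d^2}\cdot d\cdot S=\frac Sd .
\]
Since $K_2=\Sstar/d$, Claims~\ref{clm:select} and~\ref{clm:beta} give $\E f_{\omega_1}\le\beta_2+\theta\le\eps$.
\end{proof}

Let $O_{-z}$ be the owners of all slots other than $u$ and $v$. Put $W:=(z,O_{-z},T,\Pi)$, and let $P_{xy}$ be the distribution of $W$ under $\mu_{xy}$.

\begin{claim}\label{clm:product}
We can write $P_{xy}(w)=c(w)A_x(w)B_y(w)$ with nonnegative factors. Moreover, under $\mu_{xy}$ and given $W=w$, the inputs $\alpha$ and $b$ are independent, and the law of $\alpha$ does not depend on $y$.
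\end{claim}

\begin{proof}
The distribution of $(z,O_{-z},T)$ does not depend on $x,y$; let $c(w)$ be the probability of the value it takes in $w$. Given this value, $\alpha$ and $b$ are independent, the law of $\alpha$ does not depend on $y$, and that of $b$ does not depend on $x$.

With $T$ fixed, the pairs $(\alpha,b)$ that produce the transcript in $w$ form a rectangle. Let $A_x(w)$ and $B_y(w)$ be the conditional probabilities of its two sides. This gives the formula. Conditioning on the rectangle conditions $\alpha$ and $b$ separately, which gives the rest.
\end{proof}

\begin{lemma}\label{lem:plant}
$\tv{P_{11}-P_{10}}\le16\eps+8\sqrt\eps$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the event under $\nu$ that Alice owns both $u$ and $v$. It has probability $1/4$ and is determined by $(O,z)$. On $\mathcal F$, the pair $(\cV_1,z)$ carries the same information as $W$, and $\xi:=(a_u,a_v)$ is uniform on $\{0,1\}^2$ given $(O,z)$. So Claim~\ref{clm:bits} gives
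\[
4\eps\ \ge\ \E\Big[\tv{\law(\xi\mid W,\mathcal F)-\mathrm{Unif}}\ \Big|\ \mathcal F\Big]
=\frac14\sum_{e\in\{0,1\}^2}\tv{\law(W\mid\xi=e,\mathcal F)-\law(W\mid\mathcal F)} .
\]
The equality holds because both sides are the distance, given $\mathcal F$, between the law of $(\xi,W)$ and the product of its marginals.

Now $\law(W\mid\xi=(x,x),\mathcal F)=P_{x0}$. Keeping the terms $e=(0,0)$ and $e=(1,1)$, we get $\tv{P_{00}-P_{10}}\le16\eps$. The same argument for Bob gives $\tv{P_{00}-P_{01}}\le16\eps$. Hence $\tv{P_{01}-P_{10}}\le32\eps$.

By Claim~\ref{clm:product}, $P_{00}(w)P_{11}(w)=P_{01}(w)P_{10}(w)$ for every $w$. Fact~\ref{fact:cut} then gives $\tv{P_{00}-P_{11}}\le\sqrt{64\eps}$. The lemma follows from the triangle inequality.
\end{proof}

\subsection{Step 3: The Last Message}

\begin{claim}\label{clm:last}
Under $\mu_{10}$, no function of $(W,\Pi^{\mathrm{last}})$ equals $Y_z$ with probability more than $2^{-h}+16\theta$.
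\end{claim}

\begin{proof}
We work under $\nu$ first. Given $Z:=(O,T,a,b)$, the labels are independent and uniform. The target is uniform among $\Sstar$ possibilities given $Z$, all labels, and the transcript. Fact~\ref{fact:info} and Cauchy--Schwarz therefore give
\[
\E\tv{\law(Y_z\mid Z,\Pi,\Pi^{\mathrm{last}},z)-\mathrm{Unif}}\le\sqrt{S/\Sstar}=\theta .
\]
The event that $\mathcal F$ holds and $a_u=a_v=1$ is determined by $(Z,z)$ and has probability $1/16$. Given this event, the expectation is at most $16\theta$, and the inputs, $z$, and $O_{-z}$ are distributed as in $\mu_{10}$. Finally, $W$ is a function of $(Z,\Pi,z)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main} for $p+1$ players]
By Claim~\ref{clm:product}, the law of $\alpha$ given $W=w$ is the same under $\mu_{10}$ and $\mu_{11}$, whenever both are defined. Given $w$, both $Y_z$ and $\Pi^{\mathrm{last}}$ are functions of $\alpha$. Let $g(w)\in[0,1]$ be the best probability of guessing $Y_z$ from $\Pi^{\mathrm{last}}$ under this law. It is defined on the supports of both $P_{10}$ and $P_{11}$. Claim~\ref{clm:last} says that $\E_{P_{10}}g\le2^{-h}+16\theta$.

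Under $\mu_{11}$, Property~\ref{prop:decode} turns the output into a guess for $Y_z$ that is correct whenever the output is an MIS. This guess is a function of $(W,\Pi^{\mathrm{last}},b)$, and $b$ is independent of $\alpha$ given $W$. By Lemma~\ref{lem:plant}, the success probability is thus at most
\[
\E_{P_{11}}g\ \le\ 2^{-h}+16\theta+16\eps+8\sqrt\eps\ \le\ 2^{-h}+16p\theta+8\sqrt{p\theta}.
\]
This proves the lemma if $p\theta\le1$, and otherwise the lemma is trivial.
\end{proof}

\subsection{Two Players}\label{sec:two}

Name the players so that Alice sends the last message, and number the messages $p,\dots,1$. Then Alice sends the odd-numbered messages and Bob the even-numbered ones. Give $T_r$, with its edges, to the player who does \emph{not} send message $r$. For $r\ge2$, let
\[
\cV_r:=(O,\ T_{>r},\ \text{messages }p,\dots,r),
\]
and keep $\cV_1=(O,T,\Pi)$, where $\Pi$ consists of messages $p,\dots,2$.

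The two players' inputs are independent given any view, by Fact~\ref{fact:rect}. (V1) holds because the holder of $T_p$ has not spoken. (V2) holds because $T_r$ and message $r-1$ both come from the player who does not hold $T_{r-1}$. (V3) holds because Alice holds $T_2$.

Property (V4) may fail. It was used only in the case $c=a$ of Claim~\ref{clm:bits}, which we now prove differently. If $p=2$, Alice has not yet spoken, so $\law(a\mid\cV_1)=\law(a\mid O)$.

If $p\ge3$, then $\cV_1$ consists of $(\cV_3,T_2)$ together with $T_3$ and message $2$, both of which come from Bob. Hence $\law(a\mid\cV_1)=\law(a\mid\cV_3,T_2)$. For a node $\omega$ of height $2$, let $a^\omega$ be Alice's bits in the leaves below $\omega$, and put
\[
f_\omega:=\tv{\law(a^\omega\mid\cV_3,T_2)-\law(a^\omega\mid O)}.
\]
The quantity in Claim~\ref{clm:bits} is at most $\E f_{\omega_2}$. Fact~\ref{fact:info}, with the conditioning variable $(O,T_{>3},T_2)$, gives $\E\sum_\omega f_\omega^2\le S$. Different players hold $T_2$ and $T_3$, so Claim~\ref{clm:select} applies with $r=3$ and $X=T_2$. It gives $\E f_{\omega_2}\le\beta_3+\theta\le\eps$.

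The remaining steps are unchanged, which completes the proof of Lemma~\ref{lem:main}.

\subsection{Concluding the Proof of Theorem~\ref{thm:cc}}

Fix the randomness of the protocol so that it succeeds with probability at least $\delta$ under $\mu_{11}$. This does not increase its worst-case cost $S$. Since $2^{-h}\le\delta/2$, Lemma~\ref{lem:main} gives $\sqrt{p\theta}\ge\delta/48$. By Lemma~\ref{lem:params}, for $\Delta_0$ large enough,
\[
S\ \ge\ \frac{(\delta/48)^4}{p^2}\,\Sstar\ \ge\ n\cdot2^{\lambda-13p\gamma}\ \ge\ n\cdot\Delta^{1/L_p}\cdot2^{-14p\sqrt{\lambda\Lambda}} .
\]
The last step uses $\gamma\le1.01\sqrt{\lambda\Lambda}$.\qed

\section{A Matching Algorithm}

\begin{theorem}\label{thm:alg}
Let $p\ge2$ and $1\le\Delta\le n$. There is a randomized $p$-pass algorithm for $n$-vertex graphs of maximum degree at most $\Delta$ that uses $n\Delta^{1/L_p}\polylog n$ bits, where the polylogarithmic factor does not depend on $p$. It outputs an MIS with probability at least $1-1/n$ and otherwise reports failure. The edge order may change between passes, provided that all orders are fixed in advance.
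\end{theorem}

\begin{corollary}\label{cor:alg}
MIS has a semi-streaming algorithm with $\log\log n-\log\log\log n+O(1)$ passes. For each fixed $p\ge2$, it has $p$-round $(p+1)$-party protocols and $p$-message two-party protocols of cost $n^{1+1/L_p}\polylog n$.
\end{corollary}

\begin{proof}
Take $\Delta=n$. For the first statement, choose the least $p$ with $L_p\ge\log n/\log\log n$. The multi-party protocol is the usual simulation. For two players, let pass $i$ read first the edges of the sender of the $i$-th message and then those of its recipient. The recipient finishes pass $i$ and starts pass $i+1$ before replying, so each pass costs one message.
\end{proof}

\subsection{The Algorithm}

We may assume that $n$ is large. We may also assume $p\le\log\log n+2$, since $\Delta^{1/L_p}\le2$ once $p\ge\log\log n+1$. Set
\[
\sigma:=\lceil\Delta^{1/L_p}\rceil,\qquad\tau:=\lceil10\ln n\rceil,\qquad s:=2\tau\sigma .
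\]
The algorithm builds independent sets $\emptyset=I_0\subseteq I_1\subseteq\cdots\subseteq I_{p-1}$. Let $R_i$ be the set of vertices that are neither in $I_i$ nor adjacent to it, and let $R_{-1}:=V$. Pass $i$ also produces sampling rates $\rho_i:R_{i-1}\to(0,1]$, starting from $\rho_0\equiv1/\Delta$. We write $\rho(X):=\sum_{v\in X}\rho(v)$.

\begin{mdframed}
\textbf{Pass $i$, for $1\le i\le p-1$.} We know $I_{i-1}$, $R_{i-2}$, and $\rho_{i-1}$.
\begin{enumerate}
\item Mark the vertices of $R_{i-2}\setminus I_{i-1}$ as \emph{alive}. Give each of them a counter $\deg_i(v):=0$ and an independent uniform $x_v\in\{1/n^2,2/n^2,\dots,1\}$. The current \emph{threshold} of $v$ is
\[
\sqrt{\frac{s}{\deg_i(v)}}\quad\text{if }i\le p-2,\qquad\qquad\frac1{\sigma\,\rho_{i-1}(v)\deg_i(v)}\quad\text{if }i=p-1,
\]
read as $\infty$ when the counter is $0$. Vertex $v$ \emph{qualifies} while $x_v$ is at most its threshold.
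\item When an edge with an endpoint in $I_{i-1}$ arrives, its other endpoint stops being alive. When an edge with two alive endpoints arrives, call it \emph{live} and increment both counters. Then store it if both endpoints qualify (for $i\le p-2$), or if at least one does (for $i=p-1$).
\item At the end, the alive vertices are exactly $R_{i-1}$. For $v\in R_{i-1}$, let $\rho_i(v)$ be the minimum of $1$ and its final threshold. Call $v$ \emph{sampled} if $x_v\le\rho_i(v)$.
\item Obtain $I_i$ by scanning the sampled vertices in order of identifiers and adding them greedily to $I_{i-1}$. If $i=p-1$, also compute $R_{p-1}$. Discard the stored edges.
\end{enumerate}
\textbf{Pass $p$.} Store $G[R_{p-1}]$, and output the union of $I_{p-1}$ and an MIS of this graph.
\end{mdframed}

Every edge of $G[R_{i-1}]$ is live in pass $i$. Thresholds only decrease, so a sampled vertex qualifies throughout the pass. Thus every edge between sampled vertices is stored. For $i=p-1$, so is every edge of $G[R_{i-1}]$ with a sampled endpoint. Step 4 can therefore be carried out, and the output is always an MIS. It remains to bound the number of stored edges.

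\subsection{Residual Sparsity for Prefixes}

Fix the outcome of the passes before pass $i$. Then the live edges, the counters, $R_{i-1}$, and $\rho_i$ are all fixed, as they do not depend on the values $x_v$ of pass $i$. Every rate is at least $1/n^2$. Hence the vertices $v\in R_{i-1}$ are sampled independently, each with probability at least $\rho_i(v)/2$.

\begin{lemma}\label{lem:hit}
For $1\le i\le p-1$ and any fixed $X\subseteq V$,
\[
\Pr\big[X\cap I_i=\emptyset\ \text{ and }\ \rho_i(X\cap R_i)>\tau\big]\le n^{-5}.
\]
\end{lemma}

\begin{proof}
Scan $R_{i-1}$ in order of identifiers. Call $v$ \emph{examined} if it has no neighbor in the current independent set when it is reached, and only then reveal whether it is sampled. Consider the quantity
\[
\mathbf 1[\text{no vertex of $X$ has been added}]\cdot\exp\Big(\tfrac12\,\rho_i(\text{examined vertices of }X)\Big).
\]
It starts at $1$ and is a supermartingale, because $(1-\rho/2)e^{\rho/2}\le1$. Every vertex of $X\cap R_i$ is examined. So on the event in question, the final value exceeds $e^{\tau/2}\ge n^5$. Markov's inequality finishes the proof.
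\end{proof}

List the neighbors of each vertex in the order in which its edges arrive in pass $i+1$. Let $\cE_i$ be the event that every prefix $X$ of every such list with $X\cap I_i=\emptyset$ satisfies $\rho_i(X\cap R_i)\le\tau$. The event $\cE_0$ always holds, since $|X|\le\Delta$. For $i\ge1$, Lemma~\ref{lem:hit} and a union bound give $\Pr[\cE_i]\ge1-n^{-3}$.

From now on, $\deg_i(v)$ denotes the final value of the counter.

\begin{lemma}\label{lem:count}
For $1\le i\le p-1$, if $\cE_{i-1}$ holds, then
\[
\sum_{v\in R_{i-1}}\rho_{i-1}(v)\deg_i(v)\le\tau n .
\]
\end{lemma}

\begin{proof}
For $u\in V$, let $X_u$ be the longest prefix of its list in pass $i$ that avoids $I_{i-1}$. If $uv$ is live, then $v\in X_u$. Counting each term from the side of $u$, the sum is at most $\sum_u\rho_{i-1}(X_u\cap R_{i-1})\le\tau n$.
\end{proof}

\subsection{The Potential Function}

Define $\Phi_i:=\sum_{v\in R_{i-1}}1/\rho_i(v)$.

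\begin{lemma}\label{lem:phi}
Suppose that $\cE_0,\dots,\cE_{i-1}$ hold. If $0\le i\le p-2$, then $\Phi_i\le2n\sigma^{L_{p-i}}$. If $i=p-1$, then $\Phi_i\le2\tau\sigma n$.
\end{lemma}

\begin{proof}
We have $\Phi_0=n\Delta\le n\sigma^{L_p}$. Let $1\le i\le p-2$. By Cauchy--Schwarz, Lemma~\ref{lem:count}, and $R_{i-1}\subseteq R_{i-2}$,
\begin{align*}
\Phi_i&\le n+\sum_{v\in R_{i-1}}\sqrt{\frac{\deg_i(v)}s}\\
&\le n+\frac1{\sqrt s}\Big(\sum_{v\in R_{i-1}}\rho_{i-1}(v)\deg_i(v)\Big)^{1/2}\Big(\sum_{v\in R_{i-1}}\frac1{\rho_{i-1}(v)}\Big)^{1/2}
\ \le\ n+\sqrt{\frac{n\,\Phi_{i-1}}{2\sigma}} .
\end{align*}
By induction, $\Phi_{i-1}\le2n\sigma^{2L_{p-i}+1}$. So the right side is at most $n+n\sigma^{L_{p-i}}\le2n\sigma^{L_{p-i}}$.

For $i=p-1$, Lemma~\ref{lem:count} gives directly
\[
\Phi_{p-1}\le n+\sigma\sum_{v\in R_{p-2}}\rho_{p-2}(v)\deg_{p-1}(v)\le n+\sigma\tau n\le2\tau\sigma n.\qedhere
\]
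\end{proof}

\subsection{Concluding the Proof of Theorem~\ref{thm:alg}}

Fix an outcome of the passes before pass $i$ in which $\cE_0,\dots,\cE_{i-1}$ hold. We bound the number of edges stored in pass $i$.

\paragraph{Case $i\le p-2$.}
Consider an edge that is the $j$-th live edge of one endpoint and the $k$-th of the other. It is stored with probability at most $s/\sqrt{jk}\le\frac s2(\frac1j+\frac1k)$. Summing over the live edges, the expected number stored is at most $\frac s2n(1+\ln n)\le\tau^2\sigma n$.

\paragraph{Case $i=p-1$.}
A vertex $v\in R_{p-3}$ qualifies at its $j$-th live edge with probability at most $1/(\sigma\rho_{p-2}(v)j)$. Lemma~\ref{lem:phi} gives $\Phi_{p-2}\le2n\sigma^2$. So the expected number stored is at most $(1+\ln n)\Phi_{p-2}/\sigma\le\tau^2\sigma n$.

\paragraph{Case $i=p$.}
Charge each edge of $G[R_{p-1}]$ to an endpoint of smaller rate $\rho_{p-1}$, breaking ties arbitrarily. A vertex $u\in R_{p-1}$ has no neighbor in $I_{p-1}$. By $\cE_{p-1}$, its neighbors in $R_{p-1}$ have total rate at most $\tau$, so it is charged at most $\tau/\rho_{p-1}(u)$ times. The number of edges is therefore at most $\tau\Phi_{p-1}\le2\tau^2\sigma n$.

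\medskip
Abort a run as soon as one pass stores more than $4p\tau^2\sigma n$ edges. By Markov's inequality and a union bound, this happens with probability at most $p\cdot\frac1{4p}+pn^{-3}\le\frac12$. Apart from the stored edges, a run keeps $O(\log n)$ bits per vertex, since rates are determined by integer counters. Running $\lceil\log n\rceil$ independent copies in parallel, and outputting the answer of any copy that does not abort, proves the theorem.\qed

\appendix
\section{Background on Information Theory}\label{app:info}

Both facts below are standard. See~\cite{CT06} for mutual information and Pinsker's inequality.

\begin{fact}\label{fact:info}
Let $X_1,\dots,X_k$ be independent given $Z$, and let $\Pi$ take at most $2^S$ values. Then
\[
\E\sum_{i=1}^k\tv{\law(X_i\mid Z,\Pi)-\law(X_i\mid Z)}^2\le S .
\]
\end{fact}

\begin{proof}
By Pinsker's inequality, the expectation of the $i$-th term is at most $\mathbb I(X_i;\Pi\mid Z)$. By conditional independence and the chain rule,
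\[
\sum_i\mathbb I(X_i;\Pi\mid Z)\le\mathbb I(X_1,\dots,X_k;\Pi\mid Z)\le\mathbb H(\Pi)\le S.\qedhere
\]
\end{proof}

\begin{fact}[Cut and paste~\cite{BJKS04}]\label{fact:cut}
If distributions $P,P',Q,Q'$ satisfy $P(w)P'(w)=Q(w)Q'(w)$ for all $w$, then $\tv{P-P'}\le\sqrt{2\tv{Q-Q'}}$.
\end{fact}

\begin{proof}
Let $\varphi:=\sum_w\sqrt{P(w)P'(w)}=\sum_w\sqrt{Q(w)Q'(w)}$. Then
\[
\varphi\ge\sum_w\min\{Q(w),Q'(w)\}=1-\tv{Q-Q'}.
\]
Write $|P-P'|=|\sqrt P-\sqrt{P'}|\,(\sqrt P+\sqrt{P'})$ and apply Cauchy--Schwarz. This gives $\tv{P-P'}^2\le1-\varphi^2\le2(1-\varphi)$.
\end{proof}

\end{document}
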